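# Sharp unique continuation for discrete harmonic functions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $u$ be discrete harmonic in $\{-n,\dots,n\}^d$. We prove that $|u|\ge\frac12|u(0)|$ at no fewer than $c_dn^{\lfloor d/2\rfloor+1}$ sites. The exponent is optimal, even for the number of sites where $u\neq0$. This proves Wang's support conjecture and gives a sharp higher-dimensional form of the Liouville theorem of Buhovsky, Logunov, Malinnikova and Sodin. We also obtain the optimal count for every eigenvalue, at the threshold $e^{-Cn}|u(0)|$. For arbitrary potentials we obtain the optimal count $c_dn^{\lceil d/2\rceil}$ conjectured by Li.

## 1. Introduction

Let $Q_r=\{x\in\mathbb Z^d:|x|_\infty\le r\}$ and $Au(x)=\sum_{|y-x|_1=1}u(y)$. A function $u:Q_n\to\mathbb C$ satisfies an equation or inequality involving $A$ *in $Q_n$* if it does so at every point of $Q_{n-1}$. It is *harmonic* if $Au=2du$. Throughout, $n\ge1$ is an integer.

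Solutions of $Au=\lambda u$ can be very sparse. Put

$$
K(d,\lambda)=\begin{cases}\lfloor d/2\rfloor+1,&\lambda\ne0,\\ \lceil d/2\rceil,&\lambda=0.\end{cases}
$$

The function $(-1)^{x_1}\mathbf 1_{\{x_1+x_2=0\}}$ is annihilated by $A$ on $\mathbb Z^2$. Take the product of $d-K$ copies of it, in disjoint pairs of variables, with a suitable exponential in the remaining variables. This gives a solution of $Au=\lambda u$ with $u(0)=1$ and exactly $(2n+1)^{K}$ nonzero values in $Q_n$ [BLMS, W]. The unique continuation problem asks whether every solution is quantitatively large on a set of at least this order.

### Previous results

* In dimension two, Buhovsky, Logunov, Malinnikova and Sodin [BLMS] proved that a harmonic function satisfies $|u|\ge e^{-Cn}|u(0)|$ at $cn^2$ sites. They also proved that a harmonic function bounded on a $1-\varepsilon$ portion of $\mathbb Z^2$ is constant. This extends to periodic planar graphs [BCG], but the examples above show that it fails for $d\ge3$.
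* For Schrödinger equations with bounded potential on $\mathbb Z^3$, Li and Zhang [LZ] found $cn^2/\log n$ sites with $|u|\ge e^{-Cn^3}|u(0)|$. Building on Li's theorem for simplices [L2], Liu, Shi and Zhang [LSZ] found $cn^{\lceil d/2\rceil}/\log n$ sites with $|u|\ge e^{-Cn^2}|u(0)|$ for all $d\ge3$. This settled Li's support conjecture [L1, Conjecture 1.2] up to the logarithm. Stronger counts are known for random potentials [LLZ].
* Let $m_d(n)$ be the minimum of $|\operatorname{supp}u\cap Q_n|$ over harmonic functions on $\mathbb Z^d$ with $u(0)\neq0$. Wang [W] proved $m_3(n)\asymp n^2$ and $m_d(n)\ge cn^{d^2/(2d-1)}$. He conjectured that $m_d(n)\asymp n^{\lfloor d/2\rfloor+1}$.

Thus the best bounds for $m_d(n)$ fell short of the conjecture by a logarithm for odd $d\ge5$, and by a factor of at least $n^{5/7}$ for even $d\ge4$.

### New results

**Theorem 1.** *Let $d\ge3$. There is $c_d>0$ such that every function $u$ harmonic in $Q_n$ satisfies*
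$$
\#\{x\in Q_n:\ |u(x)|\ge\tfrac12|u(0)|\}\ \ge\ c_d\,n^{\lfloor d/2\rfloor+1}.
$$

No growth condition is imposed on $u$, and the threshold does not decay with $n$.

**Corollary 2.** *Let $d\ge3$.*

1. *$m_d(n)\asymp n^{\lfloor d/2\rfloor+1}$.*
2. *If $u$ is harmonic on $\mathbb Z^d$ and*
$$
\liminf_{n\to\infty}\frac{\#\{x\in Q_n:|u(x)|>1\}}{n^{\lfloor d/2\rfloor+1}}<c_d,
$$
*then $u$ is constant.*

Part 1 follows from Theorem 1 and the examples. For part 2, a nonconstant harmonic function is unbounded by the classical Liouville theorem. Apply Theorem 1 to cubes centred at a point where $|u|>2$.

**Theorem 3.** *Let $d\ge2$ and $\lambda\in\mathbb C$. There are $c=c(d)>0$ and $C=C(d,\lambda)$ such that every solution of $Au=\lambda u$ in $Q_n$ satisfies*
$$
\#\{x\in Q_n:\ |u(x)|\ge e^{-Cn}|u(0)|\}\ \ge\ c\,n^{K(d,\lambda)}.
$$

**Theorem 4.** *Let $d\ge2$. There are $c,C>0$, depending only on $d$, such that if $|Au|\le\Lambda|u|$ in $Q_n$, then*
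$$
\#\{x\in Q_n:\ |u(x)|\ge(1+\Lambda)^{-n}e^{-Cn^2}|u(0)|\}\ \ge\ c\,n^{\lceil d/2\rceil}.
$$

Theorem 4 removes the logarithm from [LZ, LSZ]. Since $c$ does not depend on $\Lambda$, it gives Li's conjectured support bound for every potential. By the examples, all the counting exponents above are optimal.

### Method

Suppose that $E=\{|u|>1\}$ has far fewer than $n^K$ points. We place a simplex around the origin so that, at every scale $\ell$, the $\ell$-neighbourhood of each face of codimension $K$ contains far fewer than $\ell^K$ points of $E$. We then maximize $|u|e^{-\psi}$ over the simplex for a strictly concave weight $\psi$.

The position of the maximum selects a scale $\ell$ and a face of dimension $d-K+1$. The sparsity of $E$ at that scale forces $u$ to satisfy a short approximate recurrence parallel to that face. Such a recurrence is incompatible with a large strictly concave peak.

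The construction of the recurrence starts from two devices in [W]: the commutator identity (3.3) and the norm polynomial $R$ of Section 3. A polynomial vanishing where $u$ is large is also used in [B]. The passage from Theorem 3 to Theorem 1 adapts the three-circle argument of [GM, BLMS].

### Notation

Let $T^wu(x)=u(x+w)$, $T_i=T^{e_i}$ and $V_i=T_i-T_i^{-1}$. For a Laurent polynomial $h=\sum h_wT^w$, put $\|h\|=\sum|h_w|$, and let $\|h\|_{\mathbb T}$ be its maximum modulus on the unit torus. Its *radius* is $\max\{|w|_1:h_w\neq0\}$. We write $B_r(x)$ for the $\ell^1$ ball in $\mathbb Z^d$. Constants depend only on $d$ unless stated otherwise.

## 2. Four lemmas

**Lemma 2.1 (choice of centre).** *Let $1\le K\le d$, $0<\eta<1$, and let $N\ge1$ be an integer. Let $\Pi$ be a family of at most $2^{d+1}$ affine maps $\mathbb Z^d\to\mathbb Z^K$ of rank $K$. If $E\subset\mathbb Z^d$ and $|E|\le c(d,\eta)N^K$, then some $\gamma\in Q_N$ satisfies*
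$$
\#\{x\in E:|\pi(x-\gamma)|_\infty\le s\}\le\eta s^K\qquad(\pi\in\Pi,\ s=1,2,\dots).\tag{2.1}
$$
*In particular, $\pi(x-\gamma)\ne0$ for all $x\in E$ and $\pi\in\Pi$.*

*Proof.* Fix $\pi$, with linear part $\pi'$. Call $\zeta\in\mathbb Z^K$ bad if, for some integer $s\ge1$, the cube $\zeta+[-s,s]^K$ contains $\pi(x)$ for more than $\eta s^K$ points $x\in E$. By Vitali's covering lemma, there are disjoint such cubes whose triples cover all bad points. Hence there are at most $7^K|E|/\eta$ bad points.

Each fibre of $\pi'$ contains at most $(2N+1)^{d-K}$ points of $Q_N$. So (2.1) fails for at most $2^{d+1}7^K\eta^{-1}|E|(2N+1)^{d-K}$ points $\gamma$. This is less than $|Q_N|$ when $c(d,\eta)$ is small. ∎

The next lemma is an inequality of Gelfond–Mahler type for factors of unequal degree.

**Lemma 2.2.** *Let $k\le d+1$ and let $1\le\ell\le n$ be integers. Let $h,v$ be Laurent polynomials with exponents in $[-\ell,\ell]^k$ and $[-n,n]^k$ respectively. Then some coefficient of $hv$ has modulus at least $e^{-C\sqrt{n\ell}}\|h\|\|v\|$.*

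*Proof.* First let $k=1$ and $h\ne0$. After multiplying by monomials, $h$ and $v$ are polynomials with $\deg h\le2\ell$ and $\deg hv\le4n$. Write $h=\kappa h_1h_2$, where
$$
h_1=\prod_j(1-\alpha_jX),\qquad h_2=\prod_j(X-\alpha_j'),\qquad|\alpha_j|,|\alpha_j'|\le1.
$$
The Taylor coefficients of $1/h_1$ are dominated by those of $(1-X)^{-2\ell}$. Thus $\|w\|\le\beta\|h_1w\|$ whenever $\deg w\le4n$, where $\beta=\binom{4n+2\ell}{2\ell}$. Reversing the order of coefficients gives the same bound for $h_2$. Therefore
$$
\|h\|_{\mathbb T}\|v\|_{\mathbb T}\le4^\ell|\kappa|\,\|v\|\le4^\ell\beta^2\|hv\|\le\Theta\|hv\|_{\mathbb T},\qquad\Theta=4^\ell\beta^2(4n+1).
$$
Since $\binom{p+q}{q}=\sum_j\binom pj\binom qj\le e^{2\sqrt{pq}}$, we have $\Theta\le e^{C\sqrt{n\ell}}$.

In $k$ variables, this gives $|h(\zeta,X')v(\zeta',X')|\le\Theta\|hv\|_{\mathbb T}$ for all $\zeta,\zeta'$ on the unit circle and all $X'$ on the unit torus. Induction, applied to $h(\zeta,\cdot)$ and $v(\zeta',\cdot)$, yields $\|h\|_{\mathbb T}\|v\|_{\mathbb T}\le\Theta^k\|hv\|_{\mathbb T}$. Passing to the norms in the statement costs a factor of at most $(4n+1)^{3k}\le e^{C\sqrt{n\ell}}$. ∎

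Put $\Gamma_k=\{z\in\mathbb Z^k:\sum z_i=0\}$.

**Lemma 2.3 (a concave peak has no short recurrence).** *There are $b=b(d)>0$ and $C=C(d)$ with the following property. Let $2\le k\le d+1$, and let $\ell\ge1$ and $y_1,\dots,y_k\in[\ell,n]$ be integers. Put*
$$
U=\{z\in\Gamma_k:|z_i|\le y_i\ \forall i\},\qquad U'=\{z\in\Gamma_k:|z_i|\le y_i/2\ \forall i\}.
$$
*Suppose that $v:U\to\mathbb C$ satisfies*
$$
|v(z)|\le|v(0)|\exp\Big(b\sqrt n\sum_i\big(\sqrt{y_i+z_i}-\sqrt{y_i}\big)\Big).\tag{2.2}
$$
*If $h$ has exponents in $\Gamma_k\cap[-\ell/4,\ell/4]^k$ and $\|h\|=1$, then*
$$
|v(0)|\le e^{Cn}\max_{U'}|h(T)v|.
$$

*Proof.* Let $\xi_i=\frac b2\sqrt{n/y_i}$, so that $|\xi\cdot z|\le kbn/2$ on $U$. Put $\tilde h_w=e^{\xi\cdot w}h_w$ and $\tilde v(z)=e^{-\xi\cdot z}v(z)$, extended by zero to $\mathbb Z^k$. The identity
$$
\sqrt{y+z}-\sqrt y=\frac z{2\sqrt y}-\frac{\sqrt y}2\big(\sqrt{1+z/y}-1\big)^2
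$$
shows that $|\tilde v(z)|\le e^{-b\sqrt{n\ell}/150}|v(0)|$ whenever some $|z_i|\ge y_i/4$. Consequently
$$
|\tilde h(T)\tilde v(z)|\le e^{-b\sqrt{n\ell}/150}\|\tilde h\|\,|v(0)|\qquad(z\notin U').
$$

The numbers $\tilde h(T)\tilde v(z)$ are the coefficients of $\tilde h(X^{-1})\sum_z\tilde v(z)X^z$. By Lemma 2.2, one of them has modulus at least $e^{-C'\sqrt{n\ell}}\|\tilde h\||v(0)|$, where $C'$ does not depend on $b$. Fix $b>150C'$. Unless $v(0)=0$, this coefficient corresponds to a point $z\in U'$.

At that point $\tilde h(T)\tilde v(z)=e^{-\xi\cdot z}h(T)v(z)$. Since $\|\tilde h\|\ge e^{-kbn/2}$, the lemma follows. ∎

We will have no upper bound for $u$ on the exceptional set. We therefore need polynomials that vanish on it exactly, and whose size is controlled by their leading part.

**Lemma 2.4 (lifting leading forms).** *Let $k\le d$ and $F\subset\{-n,\dots,n\}^k$. For $0\le m\le n$ there is a subspace $G_m$ of the complex homogeneous polynomials of degree $m$ in $k$ variables such that:*

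1. *$\sum_{m=0}^n\operatorname{codim}G_m\le2|F|$.*
2. *For each $g\in G_m$ there is a polynomial $f$ of degree at most $m$, with degree-$m$ part $g/m!$, such that $f=0$ on $F$ and $|f|\le e^{Cn}\|g\|$ on $\{-n,\dots,n\}^k$.*

*Proof.* Give the real polynomials of degree at most $n$ the Euclidean structure in which the polynomials $\binom X\alpha=\prod_i\binom{X_i}{\alpha_i}$ are orthonormal. Evaluation at a point of $\{-n,\dots,n\}^k$ is the inner product with an integer vector of length at most $(n+1)^{k/2}4^{kn}\le H:=8^{dn}$.

Let $\mathcal I_m$ be the space of polynomials of degree at most $m$ that vanish on $F$. Let $\mathcal L_m$ be its lattice of integer vectors, and $\Delta_m$ the covolume of $\mathcal L_m$ in $\mathcal I_m$. We put $\mathcal I_{-1}=0$ and give the zero lattice covolume $1$.

The integer lattices of a rational subspace and of its orthogonal complement have the same covolume [S]. The complement of $\mathcal I_n$ has a basis of at most $|F|$ evaluation vectors. Hadamard's inequality therefore gives $\Delta_n\le H^{|F|}$.

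Let $\mathcal N_m$ be the orthogonal complement of $\mathcal I_{m-1}$ in $\mathcal I_m$. The orthogonal projection of $\mathcal L_m$ to $\mathcal N_m$ is a lattice of covolume $\Delta_m/\Delta_{m-1}$. Let $\tau_m$ be the projection onto the coordinates with $|\alpha|=m$. It is injective on $\mathcal N_m$, and it maps this lattice onto $\tau_m\mathcal L_m$. The latter consists of integer vectors, so its covolume is at least $1$.

Hence the singular values of $\tau_m|_{\mathcal N_m}$ lie in $(0,1]$ and have product at least $\Delta_{m-1}/\Delta_m$. Their product over all $m$ is at least $H^{-|F|}$. So at most $|F|$ of them, in total, are smaller than $1/H$.

Let $\mathcal N_m'\subset\mathcal N_m$ be spanned by the singular vectors with singular value at least $1/H$. Let $G_m$ be the complex span of the degree-$m$ parts of its elements. Since $\sum_m\dim\mathcal N_m=\dim\mathcal I_n$ and $\operatorname{codim}\mathcal I_n\le|F|$, property 1 holds.

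For $g=\sum g_\alpha X^\alpha\in G_m$, choose $f\in\mathcal N'_m\otimes\mathbb C$ with degree-$m$ part $g/m!$. Then $\tau_mf=(g_\alpha\alpha!/m!)_\alpha$ has length at most $\|g\|$. Thus $f$ has length at most $H\|g\|$, and its values on the cube have modulus at most $H^2\|g\|$. ∎

## 3. Sparse eigenfunctions satisfy short recurrences

Fix $\lambda\in\mathbb C$, and put
$$
P=A-\lambda,\qquad K=K(d,\lambda),\qquad t=d-K+1.
$$
Then $K\le t+1$. In this section and the next, $C$ may depend on $\lambda$.

**Proposition 3.1.** *Let $\Gamma\subset\mathbb Z^d$ be a subgroup of rank $t$. There are $c_0=c_0(d,\Gamma)>0$ and $C=C(d,\Gamma,\lambda)$ with the following property. Let $Pu=0$ in $Q_n$, let $1\le\ell\le n$, and let $F\subset Q_n$ satisfy $|F|\le c_0\ell^{t+1}$. Then there is a Laurent polynomial $h$ with exponents in $\Gamma$, radius at most $\ell/4$ and $\|h\|=1$, such that*
$$
|h(T)u(x)|\le e^{Cn}
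$$
*for every $x$ satisfying*
$$
B_\ell(x)\subset Q_n,\qquad|u|\le1\text{ on }B_\ell(x)\setminus F.\tag{3.1}
$$

The polynomial $h$ has only about $\ell^t$ coefficients, while $F$ may have about $\ell^{t+1}$ points. This extra factor of $\ell$ gives the sharp exponent in even dimensions.

*Proof.* **Step 1: the norm polynomial.** The polynomial
$$
\prod_{\epsilon\in\{\pm1\}^d}\Big(\sum_i\epsilon_iW_i-\lambda\Big)
$$
is even in each $W_i$. Substituting $W_i^2=X_i^2+4$ gives a polynomial $R(X)$ of degree $2^d$. Since $(T_i+T_i^{-1})^2=V_i^2+4$, the operator $R(V)$ is a Laurent polynomial multiple of $P$.

Put $D=2^d+1$. For $0\le k<D$, let $\sigma_k$ be the sum of the homogeneous parts of $R$ of degree at most $k$. Let $Z\subset\mathbb C^d$ be the common zero set of the $\sigma_k$. We claim that $\dim Z\le t-1$.

If $v\in Z$, then $R(sv)=0$ for all $s$. So for some choice of signs,
$$
\sum_i\epsilon_i\sqrt{4+s^2v_i^2}=\lambda
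$$
identically near $s=0$. Every Taylor coefficient of $\sqrt{4+X}$ is nonzero. Hence $2\sum_i\epsilon_i=\lambda$ and $\sum_i\epsilon_iv_i^{2j}=0$ for all $j\ge1$. By Vandermonde's determinant,
$$
\sum_{i:\,v_i^2=\omega}\epsilon_i=0\quad\text{for each }\omega\ne0,\qquad\lambda=2\sum_{i:\,v_i=0}\epsilon_i.
$$
Thus each nonzero value among the $v_i^2$ occurs at least twice. If $\lambda\ne0$, some $v_i$ is also zero. The number of distinct nonzero values is therefore at most $\lfloor d/2\rfloor$ if $\lambda=0$, and at most $\lfloor(d-1)/2\rfloor$ otherwise. In both cases this bound equals $t-1$. So $Z$ lies in a finite union of linear spaces of dimension at most $t-1$, proving the claim.

The map $T\mapsto V(T)$ from $(\mathbb C^*)^d$ to $\mathbb C^d$ has finite fibres. Hence the algebra $\mathbb C[T^{\pm1}]/(\sigma_k(V):0\le k<D)$ is zero or has dimension less than $t$. The $t$ monomials given by a basis of $\Gamma$ are algebraically dependent in this algebra. We obtain a nonzero Laurent polynomial $\rho$ with exponents in $\Gamma$, and Laurent polynomials $a_k$, such that
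$$
\rho(T)=\sum_{k=0}^{D-1}a_k(T)\sigma_k(V).\tag{3.2}
$$
Normalize so that $\|\rho\|_{\mathbb T}=1$.

For all but finitely many $\lambda$ we have $\sigma_0=R(0)\ne0$, and we take $\rho=1$, $a_0=1/\sigma_0$ and the other $a_k=0$. Thus the radii in (3.2) are bounded in terms of $d$ and $\Gamma$ alone.

Set $L=\lfloor c_1\ell\rfloor$. All operators used below have radius $O_{d,\Gamma}(L)$. We choose $c_1=c_1(d,\Gamma)>0$ so that all these radii are at most $\ell/4$. If $F$ is empty, $h=1$ works. Otherwise $c_0\ell^{t+1}\ge1$, and by taking $c_0$ small we may assume $L\ge D$.

**Step 2: homogeneous relations.** Write $\operatorname{ad}_P(S)=PS-SP$, and regard a polynomial $f(x)$ as a multiplication operator. If $\deg f\le j$, then $\operatorname{ad}_P f$ equals $\sum_i(\partial_if)V_i$ plus shifts with polynomial coefficients of degree at most $j-2$. Iterating, if the degree-$j$ part of $f$ is $g/j!$, then $\operatorname{ad}_P^jf=g(V)$. Expanding the commutator and using $Pu=0$ gives
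$$
g(V)u(x')=P^j(fu)(x')\qquad\text{if }B_j(x')\subset Q_n.\tag{3.3}
$$

Take the spaces $G_j$ given by Lemma 2.4 for $F$. If $x$ satisfies (3.1) and $f$ is the lift of $g\in G_j$, then $|fu|\le e^{Cn}\|g\|$ on $B_\ell(x)$. Hence
$$
|g(V)u|\le e^{Cn}\|g\|\quad\text{on }B_{\ell/2}(x),\qquad g\in G_j,\ j\le\ell/4.\tag{3.4}
$$

Since $\sum_j\operatorname{codim}G_j\le2|F|$, averaging gives, for each $0\le k<D$, an integer $m_k\in[(2k+1)L,(2k+2)L]$ with
$$
\sum_{|j-m_k|\le D}\operatorname{codim}G_j\le\frac{2(2D+1)|F|}L.\tag{3.5}
$$

**Step 3: moving all degrees into a bounded window.** We construct a linear map $S_k$ on polynomials $q(X)$ of degree at most $L$ such that:

* $S_kq\equiv\sigma_k^{2L}q\pmod R$;
* $\|S_kq\|\le\|R\|^{2L}\|q\|$;
* every monomial of $S_kq$ has degree in $[m_k-D,m_k+D]$.

It suffices to treat $q=X^\alpha$. Put $s=(m_k-|\alpha|)/(2L)\in[k,k+1]$. Modulo $R$, we can represent $\sigma_k$ either by $\sigma_k$, whose degrees lie in $[0,k]$, or by $\sigma_k-R$, whose degrees lie in $[k+1,D]$. Both have norm at most $\|R\|$.

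Starting from $X^\alpha$, perform $2L$ rounds of multiplication. After $i$ rounds, define the *deviation* of a monomial to be its degree minus $(|\alpha|+is)$. In the next round, multiply monomials of nonnegative deviation by $\sigma_k$, and all others by $\sigma_k-R$.

In the first case the deviation changes by an amount in $[-D,0]$. In the second it changes by an amount in $[0,D]$. So all deviations remain in $[-D,D]$. The result after $2L$ rounds is the required $S_kX^\alpha$.

**Step 4: counting dimensions.** Let $\mathcal H$ be the span of the $T^w$ with $w\in\Gamma$ and $|w|_1\le L$. Then $\dim\mathcal H\ge c(\Gamma)L^t$. Using $T_i^2=V_iT_i+1$ and $T_i^{-1}=T_i-V_i$, write each $h_0\in\mathcal H$ as
$$
h_0=\sum_{\nu\in\{0,1\}^d}T^\nu q_\nu(V),\qquad\deg q_\nu\le L,\quad\|q_\nu\|\le2^L\|h_0\|,
$$
where $q_\nu$ depends linearly on $h_0$.

Require the degree-$j$ part of $S_kq_\nu$ to lie in $G_j$, for all $j,k,\nu$. By Step 3 and (3.5), these are $O_d(|F|/L)$ linear conditions on $h_0$. If $c_0$ is small, their number is less than $\dim\mathcal H$. Choose a solution with $\|h_0\|=1$.

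The operators $\sigma_k(V)^{2L}h_0(T)$ and $\sum_\nu T^\nu(S_kq_\nu)(V)$ differ by $P$ times a Laurent polynomial of radius $O_d(L)$. So for every $x$ satisfying (3.1), the bound (3.4) gives
$$
|\sigma_k(V)^{2L}h_0(T)u|\le e^{Cn}\quad\text{on }B_{\ell/4}(x),\qquad0\le k<D.\tag{3.6}
$$

Raise (3.2) to the power $2DL$. Each term of the expansion contains some $\sigma_k(V)$ at least $2L$ times. Thus
$$
\rho^{2DL}=\sum_kb_k(T)\sigma_k(V)^{2L},
$$
where $b_k$ has radius $O_{d,\Gamma}(L)$ and $\|b_k\|\le e^{CL}$. By (3.6), $|(\rho^{2DL}h_0)(T)u(x)|\le e^{Cn}$.

Finally, Lemma 2.2 gives $\|\rho^{2DL}h_0\|\ge e^{-Cn}\|\rho^{2DL}\|\ge e^{-Cn}$. Take $h=\rho^{2DL}h_0/\|\rho^{2DL}h_0\|$. ∎

## 4. Proof of Theorem 3

Let $Pu=0$ in $Q_n$ and $E=\{x\in Q_n:|u(x)|>1\}$. We prove that
$$
|E|\le c(d)\,n^K\quad\Longrightarrow\quad|u(0)|\le e^{Cn}.\tag{4.1}
$$
Applying this to $e^{(C+1)n}u/u(0)$ gives the theorem. We may assume $E\neq\emptyset$. Taking $c(d)$ small then forces $n$ to be large.

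Let $N=\lfloor n/(4d)\rfloor$, and define
$$
p_i(x)=N+x_i\quad(1\le i\le d),\qquad p_0(x)=dN-\sum_{i=1}^dx_i.
$$
These functions sum to $2dN$, and any $d$ of their linear parts are independent. Apply Lemma 2.1 to the maps $\pi_J=(p_j)_{j\in J}$, where $J\subset\{0,\dots,d\}$ and $|J|=K$. The small constant $\eta=\eta(d)$ is fixed below. We obtain $\gamma\in Q_N$. The simplex
$$
S=\{x\in\mathbb Z^d:p_i(x-\gamma)\ge0\text{ for }0\le i\le d\}
$$
contains $0$ and lies in $Q_{n/2}$.

With $b$ from Lemma 2.3, put
$$
\psi(x)=b\sqrt n\sum_{i=0}^d\sqrt{p_i(x-\gamma)},
$$
and let $x^*$ maximize $|u|e^{-\psi}$ on $S$. Since $0\le\psi\le(d+1)bn$, it suffices to show that $|u(x^*)|\le e^{Cn}$. We may assume $x^*\in E$.

Put $y_i=p_i(x^*-\gamma)$, and list the $d+1$ indices in order of decreasing $y_i$. Let $I$ consist of the first $t+1$ indices and $J$ of the last $K$. Since $(t+1)+K=d+2$, these sets share exactly one index. Let $\ell$ be the value of $y_i$ at that index. Then
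$$
y_i\ge\ell\quad(i\in I),\qquad y_j\le\ell\quad(j\in J).
$$
We have $\ell\le2dN\le n/2$. The last assertion of Lemma 2.1 gives $\ell\ge1$.

Let $\Gamma$ be the group of $w\in\mathbb Z^d$ with $p_j(w)=p_j(0)$ for all $j\notin I$. The map
$$
w\mapsto z=(p_i(w)-p_i(0))_{i\in I}
$$
identifies $\Gamma$ with $\Gamma_{t+1}$, and $|z|_\infty\le|w|_1$. Define $U$ and $U'$ as in Lemma 2.3, using $(y_i)_{i\in I}$. If $z\in U$, then $x^*+w\in S$. By the choice of $x^*$, the function $v(z)=u(x^*+w)$ satisfies (2.2).

Now set
$$
F=\{x\in E:|\pi_J(x-\gamma)|_\infty\le3\ell\}.
$$
By (2.1) and $K\le t+1$, we have $|F|\le\eta3^K\ell^{t+1}$. There are only finitely many possible groups $\Gamma$. We can therefore fix $\eta(d)$ so that Proposition 3.1 applies. Let $h$ be the resulting polynomial.

Suppose $z\in U'$ and $x=x^*+w$. Then $x\in Q_{n/2}$ and $|\pi_J(x-\gamma)|_\infty\le3\ell/2$. Hence $B_\ell(x)\subset Q_n$ and $E\cap B_\ell(x)\subset F$, so (3.1) holds. Thus $|h(T)v|\le e^{Cn}$ on $U'$. Lemma 2.3 gives $|u(x^*)|\le e^{Cn}$, which proves (4.1). ∎

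## 5. Proof of Theorem 1

We use the standard gradient estimate [La, Theorem 1.7.1]: if $u$ is harmonic in $x+Q_r$, with $r\ge1$ an integer, then
$$
|u(x+e_i)-u(x)|\le\frac{C_0}r\max_{x+Q_r}|u|.\tag{5.1}
$$
The following three-cube inequality is of the type proved in [GM, BLMS]. We include a proof in the form we need.

**Lemma 5.1.** *There is an integer $C_1=C_1(d)\ge2$ with the following property. Let $L\ge1$ be an integer and $u$ be harmonic in $Q_{C_1L}$. Suppose that $|u|>1$ at no more than $L^d$ points of $Q_L$. Then, for all integers $1\le m\le L$,*
$$
|u(0)|\le C_1^m+e^{-m}M,\qquad M=\max_{Q_{C_1L}}|u|.
$$

*Proof.* Let $\kappa=2e^2100^dC_0$, and take $C_1\ge\max(\kappa+3,100^d)$. Differences of harmonic functions are harmonic. Iterating (5.1) with $r=\lceil\kappa L/m\rceil$ gives
$$
|(T_i-1)^mu|\le\Big(\frac{C_0m}{\kappa L}\Big)^mM\quad\text{on }Q_L.
$$
By Newton's formula, on each full axis-parallel segment of $Q_L$, the function $u$ differs from a polynomial of degree less than $m$ by at most
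$$
\binom{2L}m\Big(\frac{C_0m}{\kappa L}\Big)^mM\le\delta:=100^{-dm}e^{-m}M.
$$

Suppose that $|u|\le a$ at $L$ points of such a segment. Choose $m$ of them with consecutive gaps at least $\lfloor L/m\rfloor\ge L/(2m)$. On the segment, the moduli of the corresponding Lagrange polynomials sum to at most $(8m)^{m-1}/(m-1)!\le(8e)^m$. It follows that
$$
|u|\le50^m(a+\delta)\quad\text{on the whole segment}.\tag{5.2}
$$

We claim that $|u|\le100^{jm}(1+\delta)$ on every $j$-dimensional coordinate slice of $Q_L$ that contains at most $L^j$ points where $|u|>1$. For $j=1$ this follows from (5.2). For $j>1$, split the slice into $2L+1$ parallel slices of dimension $j-1$. At least $L$ of them satisfy the induction hypothesis, so (5.2) applies on every transverse segment. The case $j=d$ proves the lemma. ∎

Now let $d\ge3$, so that $K=\lfloor d/2\rfloor+1\le d-1$. Let $u$ be harmonic in $Q_n$, and suppose that $E=\{|u|>1\}$ has at most $cn^K$ points. We show that $|u(0)|<2$ if $c$ is small. Applying this to $2u/u(0)$ proves Theorem 1. As before, we may assume that $n$ is large.

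Put $L=\lceil n^{1-1/d}\rceil$, so that $|E|\le L^d$. Let
$$
\mu_j=\max_{Q_{n/4+jC_1L}}|u|,\qquad0\le j\le j^*:=\Big\lfloor\frac n{4C_1L}\Big\rfloor.
$$
Lemma 5.1 gives $\mu_j\le C_1^m+e^{-m}\mu_{j+1}$ for $j<j^*$ and $1\le m\le L$.

Suppose that $\mu_0\ge2C_1^2$. For each $j<j^*$, take the largest $m\le L$ with $2C_1^m\le\mu_j$. Then $m\ge2$ and $\mu_{j+1}\ge e^m\mu_j/2\ge e^{m/2}\mu_j$. Therefore, with $c'=c'(d)>0$,
$$
\log\mu_{j+1}\ge\log\mu_j+c'\min(L,\log\mu_j).
$$
After $O(\log L)$ steps, $\log\mu_j\ge L$. Each further step adds at least $c'L$. Since $j^*\asymp n/L\asymp n^{1/d}$, we obtain
$$
\max_{Q_{n/2}}|u|\ge e^{c_2n},\tag{5.3}
$$
where $c_2>0$ depends only on $d$, and not on $c$.

Let $C$ be the constant in (4.1) for $\lambda=2d$, and put $\theta=\min(1/2,c_2/(2C))$. If $c$ is small enough, (4.1) applies in every cube $x+Q_{\lfloor\theta n\rfloor}$ with $x\in Q_{n/2}$. It gives $|u(x)|\le e^{c_2n/2}$, contradicting (5.3).

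Thus $|u|\le2C_1^2$ on $Q_{n/4}$. By (5.1), neighbouring values of $u$ in $Q_{n/8}$ differ by at most $C/n$. Since $Q_L$ contains a point outside $E$,
$$
|u(0)|\le1+CL/n<2.\qquad∎
$$

The last line shows that $\frac12$ in Theorem 1 can be replaced by any fixed number less than $1$, with $c_d$ depending on that number.

## 6. Proof of Theorem 4

With a variable potential, (3.3) is unavailable. We use instead the approximate simplex relation on an $\ell^1$ sphere, which underlies [LZ, L2, LSZ].

Put $K=\lceil d/2\rceil$ and $t=d-K+1\ge\max(K,2)$. Let $E=\{x\in Q_n:|u(x)|>1\}$. By scaling, it suffices to show that $|E|\le cn^K$ implies $|u(0)|\le(1+\Lambda)^ne^{Cn^2}$. Again we may assume that $n$ is large.

Let $N=\lfloor n/(4d)\rfloor$. Apply Lemma 2.1 to all projections onto $K$ coordinates, with a small $\eta=\eta(d)$. The ball $B=B_{dN}(\gamma)$ contains the origin and lies in $Q_{n/2}$. From now on we use coordinates centred at $\gamma$.

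For $a>0$, to be fixed below, let $y$ maximize $|u|e^{-\psi}$ on $B$, where
$$
\psi(x)=a|x|_1+b\sqrt n\sum_{i=1}^d\sqrt{|x_i|}.
$$
We shall bound $|u(y)|$, and may assume $y\in E$. After reflecting and permuting coordinates, $y_1\ge\dots\ge y_d\ge0$. Put $r=|y|_1$, $\ell=y_t$ and $J=\{t,\dots,d\}$. Since $|J|=K$, Lemma 2.1 gives $\ell\ge1$.

Let $F$ be the projection onto the first $t$ coordinates of
$$
\{x\in E\cap B:|x_j|\le2\ell\text{ for all }j\in J\}.
$$
Then $|F|\le\eta(2\ell)^K\le\eta2^d\ell^t$. Polynomials of degree at most $\ell/4$ in $t$ variables form a space of dimension at least $(\ell/4)^t/t!$. This exceeds $2|F|$ when $\eta$ is small. Lemma 2.4 therefore gives $m\le\ell/4$ and $g\in G_m$ with $\|g\|=1$, together with a lift $f(x_1,\dots,x_t)$.

Let $A_+u(x)$ be the sum of $u$ over those neighbours of $x$ whose $\ell^1$ norm is $|x|_1+1$. By the choice of $y$, we have $|u(x)|\le e^{-a+dbn}|u(y)|$ when $|x|_1<r$. Together with $|Au|\le\Lambda|u|$, this gives
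$$
|A_+u(x)|\le(\Lambda+d)e^{-a+dbn}|u(y)|\qquad(|x|_1=r-1).\tag{6.1}
$$

The region $\Omega=\{x_1,\dots,x_t\ge1\}$ is preserved by outward steps. On it, $A_+$ equals $T_1+\dots+T_t$ plus an operator acting only on the remaining variables. As in Step 2 of Section 3,
$$
g(T_1,\dots,T_t)=\operatorname{ad}_{A_+}^mf=\sum_{j=0}^m(-1)^j\binom mjA_+^{m-j}fA_+^j\quad\text{on }\Omega.
$$
Apply this to $u$ at a point $x\in\Omega$ with $|x|_1=r-m$ and $|x_i|\le3\ell/2$ for $i\in J$.

The term $j=0$ is a sum of at most $(2d)^m$ values of $fu$. At each point involved, either $f=0$ or $|u|\le1$. For $j\ge1$, the quantity $A_+^{m-j}fA_+^ju(x)$ is a sum of at most $(2d)^m$ products of a value of $f$ and a value of $A_+u$ on the sphere of radius $r-1$. By (6.1),
$$
|g(T)u(x)|\le e^{Cn}\big(1+(1+\Lambda)e^{-a}|u(y)|\big).\tag{6.2}
$$

Embed $\Gamma_t$ in the first $t$ coordinates, and define $U,U'$ using $y_1,\dots,y_t$. For $z\in U$ we have $|y+z|_1=r$. Hence $v(z)=u(y+z)$ satisfies (2.2).

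The polynomial $h=T_1^{-m}g(T)$ has norm $1$ and exponents in $\Gamma_t\cap[-\ell/4,\ell/4]^t$. For $z\in U'$, the bound (6.2) applies at $x=y+z-me_1$. Lemma 2.3 gives
$$
|u(y)|\le e^{C_2n}\big(1+(1+\Lambda)e^{-a}|u(y)|\big),
$$
where $C_2$ depends only on $d$, and in particular not on $a$.

Choose $e^a=2(1+\Lambda)e^{C_2n}$. Then $|u(y)|\le2e^{C_2n}$. Since $0\le\psi\le an+dbn$ on $B$, we conclude that $|u|\le(1+\Lambda)^ne^{Cn^2}$ throughout $B$. This ball contains the original origin, so the theorem follows. ∎
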